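\documentclass[11pt]{amsart}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\E}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\one}{\mathbf 1}
\newcommand{\eps}{\varepsilon}
\newcommand{\TV}{\mathrm{TV}}
\newcommand{\tmix}{t_{\mathrm{mix}}}
\newcommand{\tsep}{t_{\mathrm{sep}}}

\title[A short proof of cutoff for adjacent transpositions]{A short proof of cutoff for the adjacent transposition shuffle and the simple exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We give a short, self-contained proof of Lacoin's theorem that the adjacent
transposition shuffle of $N$ cards has a total variation cutoff at time
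$N^2\log N/(2\pi^2)$. We expose the cards in order of their labels. The
conditional law of each card is then a monotone sequence, and one cosine
coefficient controls its distance from uniform. The proof also shows that the
cutoff window is $O(N^2)$. Short additions give the same precision for the
separation distance, and for the exclusion process with any number of particles.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Some history of the shuffle}

Pick two neighboring cards at random in a deck of $N$, toss a coin to decide
whether to exchange them, and repeat. After how many rounds is the deck close to
uniform? Aldous \cite{Ald} placed the answer between the orders $N^3$ and
$N^3\log N$. Wilson \cite{Wil} narrowed it to between $\pi^{-2}N^3\log N$ and
twice that number, and conjectured that the smaller value is correct. Lacoin
\cite{Lac} proved the conjecture.

Lacoin's proof encodes permutations as surfaces, and establishes versions of the
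FKG inequality and of the censoring inequality \cite{PW} for the resulting order.
It then runs a censored dynamics in three stages, the second of which brings a
finite skeleton of the surface to equilibrium. This scheme has been adapted to
systematic scans \cite{NN} and to inhomogeneous rates \cite{TY}.

Other methods have recently been found for related shuffles. On the cycle, Defant
\cite{Def} exposes the cards in random order, obtains a polylogarithmic entropy
bound by means of an auxiliary process, and finishes with a logarithmic Sobolev
inequality. His window is $O(N^2\log\log N)$. Jiang treats the overhand shuffle
through a recursively proved $L^1$ inequality on the symmetric group \cite{J1},
and the Rudvalis shuffle through operator comparison and representation theory
\cite{J2}.

We show that much less is needed on the segment. Our proof starts from the same
entropy decomposition as Defant's, but exposes the cards in order of their labels.
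With this choice, the upper bound follows from three elementary inequalities for a
single card. It uses no censoring, no order on permutations, and no Poincar\'e or
logarithmic Sobolev inequality.

\subsection{The exclusion process}

Following only the set of positions of $k$ given cards produces the simple
exclusion process. Its cutoff on the segment is also proved in \cite{Lac}, where
the worst initial condition requires a separate coupling argument. A window of
order $N^2$ is known on the circle \cite{Lac2}. At densities bounded away from $0$
and $1$, Hermon, Kozma and Salez \cite{HKS} obtain cutoff, with a window of the
order of the relaxation time, on a wide class of graphs. Here the upper bound for
every $k$ and every initial condition is a corollary of our estimate for the
shuffle.

\section{Models and results}

\subsection{The shuffle and its total variation cutoff}

Let $N\ge2$ and $[N]:=\{1,\dots,N\}$. We work in continuous time, where the cards
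on each edge $\{x,x+1\}$ are exchanged at rate one. Let $\sigma_t(a)$ be the
position of card $a$ at time $t$, with $\sigma_0(a)=a$. The generator is
\[
\cL G(\sigma):=\sum_{x=1}^{N-1}\bigl(G(\tau_x\circ\sigma)-G(\sigma)\bigr),
\]
where $\tau_x$ is the transposition of $x$ and $x+1$. Write $P_t$ for the law of
$\sigma_t$ and $\mu$ for the uniform law on permutations, and set
\[
d^N(t):=\|P_t-\mu\|_{\TV},\qquad \tmix^N(\eps):=\inf\{t\ge0: d^N(t)\le\eps\}.
\]
By relabeling, every other initial deck gives the same distance.

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1)$,
\[
\tmix^N(\eps)=\frac{N^2\log N}{2\pi^2}+O_\eps(N^2).
\]
In particular, $2\pi^2\,\tmix^N(\eps)/(N^2\log N)\to1$ as $N\to\infty$.
\end{theorem}

The limit is \cite[Theorem 2.2]{Lac}. The window $N^2$ is the one conjectured in
\cite[Section 2.5.1]{Lac} on the basis of Wilson's heuristics. We do not know of an
earlier proof of it for this shuffle.

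\subsection{The cutoff in separation}

Let $d^N_S(t):=\max_\sigma\bigl(1-P_t(\sigma)/\mu(\sigma)\bigr)$, and let
$\tsep^N(\eps)$ be the corresponding mixing time.

\begin{theorem}\label{thm:sep}
For every $\eps\in(0,1)$, we have $\tsep^N(\eps)=\pi^{-2}N^2\log N+O_\eps(N^2)$.
\end{theorem}

\subsection{Exclusion on the segment}

For $B\subset[N]$ with $|B|=k$, the set $\sigma_t(B)$ is the exclusion process
started from $B$. Call its law $P^B_t$, and let $\mu_k$ be the uniform law on
$k$-subsets of $[N]$. We write $d^{N,k}(t)$ and $d_S^{N,k}(t)$ for the two
distances between $P_t^B$ and $\mu_k$, maximized over $B$, and $\tmix^{N,k}$,
$\tsep^{N,k}$ for the mixing times. Passing to complements, we may assume that
$k\le N/2$.

\begin{theorem}\label{thm:ex}
For every $\eps\in(0,1)$, uniformly in $1\le k\le N/2$,
\[
\tmix^{N,k}(\eps)=\frac{N^2\log k}{2\pi^2}+O_\eps(N^2),\qquad
\tsep^{N,k}(\eps)=\frac{N^2\log k}{\pi^2}+O_\eps(N^2).
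\]
\end{theorem}

These two results contain \cite[Theorems 2.3 and 2.4]{Lac}. The hypothesis
$\log k/\log\log N\to\infty$, made there for separation, is not needed.

\subsection{Links between the three statements}\label{sec:links}

Neither distance increases under the map $\sigma\mapsto\sigma(B)$. The lower bounds
for the shuffle therefore follow from those for exclusion with
$k=\lfloor N/2\rfloor$.

The upper bounds in separation follow from those in total variation, by the
standard inequality $d_S(2t)\le4d(t)$ \cite[Lemma 19.3]{LPW}. Indeed, both chains
have symmetric kernels. If $u^x$ is the density at time $t$, with respect to the
uniform law $\nu$, of the chain started at $x$, then
\begin{equation}\label{eq:half}
u^{x,y}:=P^x_{2t}(y)/\nu(y)=\nu(u^xu^y),
\end{equation}
and $u^{x,y}\ge\nu(\min(u^x,u^y))^2=(1-\|P_t^x-P_t^y\|_{\TV})^2\ge1-4d(t)$.

\subsection{Sources of the ideas}

The entropy chain rule was applied to card shuffles by Morris \cite{Mor2}. Its
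combination with conditioning on the trajectories of the exposed cards
(Section~\ref{sec:hide}) appears in Defant \cite[Section 3]{Def}, and has a
forerunner in Morris's chameleon process \cite{Mor1}. The second moment computation
for a cosine statistic is Wilson's \cite{Wil}. That one linear statistic can
control a monotone density is the idea of \cite[Lemmas 5.4 and 5.5]{Lac}.
Lemma~\ref{lem:corr} is a small extension of an inequality of Liggett. The lower
bounds follow \cite{Wil} and \cite[Section 7.1]{Lac}. Our contribution is the
ordered exposure, the three inequalities of Section~\ref{sec:decomp} that it makes
possible, and the transfer to exclusion in Section~\ref{sec:ex}.

\subsection{Organization and notation}

Section~\ref{sec:tools} collects the tools. Section~\ref{sec:upper} proves the
upper bound in Theorem~\ref{thm:main}, and Section~\ref{sec:lowTV} completes the
proof of that theorem. The remainder concerns only separation, exclusion and
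discrete time.

The letter $C$ denotes an absolute constant whose value may change. Norms of
functions on $[N]$ refer to counting measure, and monotonicity is meant in the weak
sense. For the relative entropy $H(\alpha\mid\beta):=\sum\alpha\log(\alpha/\beta)$
we use the chain rule and the textbook bounds
\begin{equation}\label{eq:pinsker}
2\|\alpha-\beta\|_{\TV}^2\le H(\alpha\mid\beta)\le
\sum_\omega\frac{(\alpha(\omega)-\beta(\omega))^2}{\beta(\omega)}.
\end{equation}

\section{A small tool box}\label{sec:tools}

\subsection{The motion of one card}

One card performs the random walk on $[N]$ with generator
$\Delta g(x):=\sum_{y\sim x}(g(y)-g(x))$. Its kernel $q_t$ is symmetric. If $g$ is
monotone, then $q_tg$ is monotone in the same direction, because two walkers that
coalesce on meeting never cross. Set
\[
T:=N^2,\qquad \lambda:=4\sin^2\frac{\pi}{2N},\qquad
\phi(x):=-\cos\frac{\pi(x-1/2)}{N}.
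\]
Then $\Delta\phi=-\lambda\phi$, $\lambda T\le\pi^2$ and $1/\lambda=N^2/\pi^2+O(1)$.

The eigenfunctions of $-\Delta$ are $\cos(j\pi(x-1/2)/N)$ for $0\le j<N$, with
eigenvalues $4\sin^2(j\pi/2N)\ge4j^2/N^2$. Hence
$|Nq_T(x,y)-1|\le2\sum_{j\ge1}e^{-4j^2}<1/2$, and so
\begin{equation}\label{eq:q}
\frac1{2N}\le q_T(x,y)\le\frac2N\qquad\text{for all }x,y\in[N].
\end{equation}
For $x<y$ we have $\phi(y)-\phi(x)=2\sin\frac{\pi(x+y-1)}{2N}\sin\frac{\pi(y-x)}{2N}$,
and the first sine is at least as large as the second. Thus $\phi$ is increasing, and
\begin{equation}\label{eq:phi}
\phi(x+1)-\phi(x)\le\sqrt\lambda,\qquad \phi(y)-\phi(x)\ge2(y-x)^2/N^2.
\end{equation}

\subsection{A correlation inequality}

The case $w\equiv1$ of the next lemma is due to Liggett
\cite[Chapter VIII, Proposition 1.7]{Lig}.

\begin{lemma}\label{lem:corr}
Let $a\in A\subset[N]$ and $w,g:[N]\to[0,\infty)$. Assume either that $w\equiv1$, or
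that $w$ is increasing and $g$ is decreasing. Then
\[
\E\Bigl[w(\sigma_t(a))\prod_{b\in A}g(\sigma_t(b))\Bigr]\le q_tw(a)\prod_{b\in A}q_tg(b).
\]
\end{lemma}

\begin{proof}
Put $w_s:=q_sw$, $g_s:=q_sg$ and
$G_s(\sigma):=w_s(\sigma(a))\prod_{b\in A}g_s(\sigma(b))$. By the product rule,
$\partial_sG_s-\cL G_s$ is a sum over edges. Up to a nonnegative factor, the edge
$\{x,y\}$ contributes
\begin{itemize}
\item $(g_s(y)-g_s(x))^2$ if it carries two cards of $A$ (when one of them is $a$,
the term coming from $\partial_sw_s$ cancels with the one from $\cL G_s$);
\item $-(w_s(y)-w_s(x))(g_s(y)-g_s(x))$ if $a$ is the only card of $A$ on it;
\item $0$ otherwise.
\end{itemize}
All these terms are nonnegative, so $s\mapsto\E G_s(\sigma_{t-s})$ is increasing.
Compare $s=0$ with $s=t$.
\end{proof}

\begin{lemma}\label{lem:two}
Let $A$ be a set of $m$ cards, let $a\ne b$ belong to $A$, and let $\delta>0$. Then
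\begin{align}
\PP\bigl(\sigma_T(a)=\max\sigma_T(A)\bigr)&\le26/m,\label{eq:last}\\
\PP\bigl(|\sigma_T(a)-\sigma_T(b)|\le\delta N\bigr)&\le16\delta.\label{eq:close}
\end{align}
By reflection, \eqref{eq:last} also holds with $\min$ in place of $\max$.
\end{lemma}

\begin{proof}
Let $\ell:=\lceil N/m\rceil\le2N/m$ and $I_j:=\{x\in[N]:x>N-j\ell\}$. If card $a$ is
the rightmost card of $A$, then for some $j\ge0$ with $j\ell<N$ it lies in
$I_{j+1}$ while no card of $A$ lies in $I_j$. By Lemma~\ref{lem:corr} with
$w=\one_{I_{j+1}}$ and $g=1-\one_{I_j}$, and by \eqref{eq:q}, this has probability
at most
\[
\frac{2(j+1)\ell}{N}\Bigl(1-\frac{j\ell}{2N}\Bigr)^m\le\frac4m(j+1)e^{-j/2}.
\]
Summing over $j$ gives \eqref{eq:last}, since $4(1-e^{-1/2})^{-2}<26$.

Next apply the lemma to the set $\{a,b\}$, with $w\equiv1$ and $g=\one_{\{x,y\}}$.
The two cards occupy a given pair $\{x,y\}$ at time $T$ with probability at most
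$(4/N)^2$. At most $\delta N^2$ pairs satisfy $0<y-x\le\delta N$, which proves
\eqref{eq:close}.
\end{proof}

\subsection{Monotone sequences}

\begin{lemma}\label{lem:mono}
If $h_1\le\dots\le h_m$ and $\sum_jh_j=0$, then for $0\le i\le m$,
\[
\sum_{j>i}h_j\ge\frac{i(m-i)}{2m^2}\,\|h\|_1.
\]
\end{lemma}

\begin{proof}
As a function of $i$, the left side is concave, vanishes at $0$ and $m$, and has
maximum $\|h\|_1/2$. It is therefore at least $\min(i,m-i)\|h\|_1/(2m)$.
\end{proof}

\section{Proof of Theorem \ref{thm:main}: the upper bound}\label{sec:upper}

\subsection{Strategy}

We expose the cards in the order $N,N-1,\dots,1$. The entropy of the deck is then a
sum of $N$ terms, each at most \emph{quadratic} in the bias of one card. If each
bias is of order $e^{-\lambda t}$, the sum is of order $Ne^{-2\lambda t}$, which
gives the right mixing time.

The obstacle is that conditioning on the exposed cards might leave the next card
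with a very rough law. Our order of exposure rules this out. The next card starts
to the right of all the other unexposed cards, and this keeps its conditional law
monotone forever. It then suffices to follow one cosine coefficient of that law.

\subsection{Hiding the first $m$ cards}\label{sec:hide}

Construct the shuffle as follows. Each edge has a Poisson clock of rate two. At
each ring a fair coin is tossed, and the two cards are exchanged on heads.

Fix $m\in\{2,\dots,N\}$. Call the cards $1,\dots,m$ \emph{hidden}, and let
$A_t:=\sigma_t([m])$ be the set of their positions. An observer sees all the rings.
The observer also sees the coin of each ring, unless both cards on the edge are
hidden. Let $\cF_t$ be the information gathered up to time $t$. It determines the
positions of the cards $m+1,\dots,N$, and hence $A_t$. The bias of card $m$ is
\[
f_t(x)=f_t^{(m)}(x):=\PP(\sigma_t(m)=x\mid\cF_t)-\frac1m\one_{A_t}(x).
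\]

Whether a coin is seen depends only on the rings and on the coins seen earlier.
Given $\cF_t$, the unseen coins are therefore independent and fair. So when the
edge $\{x,x+1\}$ rings, $f_t$ changes by the following rule:
\begin{itemize}
\item if both endpoints are in $A_t$, then $f_t(x)$ and $f_t(x+1)$ are replaced by
their average;
\item otherwise these two values are exchanged on heads, and kept on tails.
\end{itemize}
Composing these doubly stochastic operations over the interval $(t,t+T]$ gives
\begin{equation}\label{eq:Q}
f_{t+T}(y)=\sum_{x\in A_t}f_t(x)Q(x,y).
\end{equation}
Here $Q(x,y)$ is the probability, given $\cF_{t+T}$, that the card at $x$ at time
$t$ is at $y$ at time $t+T$. The rings and coins after time $t$ are independent of
$\cF_t$. Hence Lemma~\ref{lem:two} applies to this interval, conditionally on
$\cF_t$, with $A=A_t$.

\begin{lemma}\label{lem:basic}
The function $f_t$ vanishes outside $A_t$, has sum zero, and is increasing on
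$A_t$. The norms $\|f_t\|_1\le2$ and $\|f_t\|_2\le1$ decrease with $t$. Moreover,
\begin{equation}\label{eq:chain}
H(P_t\mid\mu)\le\Xi(t):=\sum_{m=2}^Nm\,\E\|f_t^{(m)}\|_2^2.
\end{equation}
\end{lemma}

\begin{proof}
The values of $f_0$ on $A_0=[m]$ are $-\frac1m,\dots,-\frac1m,1-\frac1m$. Averaging
two consecutive terms of an increasing sequence keeps it increasing. An exchange
moves at most one point of $A_t$, to a neighboring site outside $A_t$, and so does
not alter the sequence of values along $A_t$. Neither operation increases a norm.

By the chain rule, $H(P_t\mid\mu)$ is the sum over $m$ of the mean entropy of the
law of $\sigma_t(m)$ given $(\sigma_t(b))_{b>m}$, relative to the uniform law on
$A_t$. The difference of these two laws is $\E[f_t\mid(\sigma_t(b))_{b>m}]$. By
\eqref{eq:pinsker} and Jensen's inequality, the $m$th term is at most
$m\E\|f_t\|_2^2$. The term $m=1$ is zero.
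\end{proof}

\subsection{Decomposition of the proof}\label{sec:decomp}

Define the cosine coefficient
\[
Y_t:=\sum_xf_t(x)\phi(x).
\]
We need three estimates, each valid for all $t\ge0$ and $2\le m\le N$. The first
describes the decay of $Y_t$.

\begin{proposition}\label{prop:Y}
We have $\E Y_t\le2e^{-\lambda t}$ and
\[
\E Y_t^2\le4e^{-2\lambda t}+4\lambda\int_0^te^{-2\lambda(t-s)}\,\E\|f_s\|_2^2\,ds.
\]
\end{proposition}

The second says that $Y_t$ controls the $\ell^1$ norm.

\begin{proposition}\label{prop:L1}
We have $Y_t\ge0$, and for $p\in\{1,2\}$,
\[
\E\|f_{t+T}\|_1^p\le C\,\E Y_{t+T}^p+\tfrac12e^{-2\pi^2}\,\E\|f_t\|_1^p.
\]
\end{proposition}

The third says that the $\ell^1$ norm controls the $\ell^2$ norm a little later.

\begin{proposition}\label{prop:L2}
We have $m\,\E\|f_{t+T}\|_2^2\le52\,\E\|f_t\|_1^2$.
\end{proposition}

\begin{proof}[Proof of the upper bound from the three propositions]
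Set
\[
\psi_1(t):=e^{-\lambda t},\qquad \psi_2(t):=e^{-2\lambda t}+e^{-\lambda t}/m.
\]
Both satisfy $\psi_p(t)\le e^{2\pi^2}\psi_p(t+T)$. We claim that
\begin{equation}\label{eq:transfer}
\E Y_t^p\le C\psi_p(t)\ \text{ for all }t\quad\Longrightarrow\quad
\E\|f_t\|_1^p\le C\psi_p(t)\ \text{ for all }t.
\end{equation}
Indeed, the ratio $v(t):=\E\|f_t\|_1^p/\psi_p(t)$ is at most $4e^{2\pi^2}$ on
$[0,T]$, and Proposition~\ref{prop:L1} gives $v(t+T)\le C+v(t)/2$.

By Proposition~\ref{prop:Y}, we may use \eqref{eq:transfer} with $p=1$, so
$\E\|f_t\|_1\le Ce^{-\lambda t}$. As $\|f_t\|_1^2\le2\|f_t\|_1$,
Proposition~\ref{prop:L2} then gives $\E\|f_s\|_2^2\le Ce^{-\lambda s}/m$ for
$s\ge T$. For $s\le T$ we have $\|f_s\|_2^2\le1$. Inserting these two bounds in
Proposition~\ref{prop:Y} yields $\E Y_t^2\le C\psi_2(t)$.

We may now use \eqref{eq:transfer} with $p=2$. A second application of
Proposition~\ref{prop:L2} gives $m\E\|f_t\|_2^2\le C\psi_2(t)$ for $t\ge T$. Summing
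over $m$,
\begin{equation}\label{eq:Xi}
\Xi(t)\le C\bigl(Ne^{-2\lambda t}+e^{-\lambda t}\log N\bigr),\qquad t\ge T.
\end{equation}
Take $t=(\frac12\log N+s)/\lambda$ with $s\ge\pi^2$. By \eqref{eq:pinsker},
\eqref{eq:chain} and \eqref{eq:Xi}, we have $d^N(t)^2\le Ce^{-s}$. This is at most
$\eps^2$ for a suitable $s=s(\eps)$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:Y}}

Let $J_x:=(f_t(x+1)-f_t(x))(\phi(x+1)-\phi(x))$. The edge $\{x,x+1\}$ either changes
$Y_t$ by $-J_x/2$ at rate two (averaging), or changes it by $-J_x$ at rate one
(exchange). Whatever $A_t$ is, the drift of $Y_t$ is therefore
\[
-\sum_xJ_x=\sum_xf_t(x)\Delta\phi(x)=-\lambda Y_t.
\]
By \eqref{eq:phi}, the squared jumps, weighted by their rates, add up to at most
$\sum_xJ_x^2\le4\lambda\|f_t\|_2^2$. Thus
\[
\frac{d}{dt}\E Y_t=-\lambda\E Y_t,\qquad
\frac{d}{dt}\E Y_t^2\le-2\lambda\E Y_t^2+4\lambda\E\|f_t\|_2^2.
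\]
Integrate, using $|Y_0|\le2$.\qed

\subsection{Proof of Proposition \ref{prop:L1}}

At any given time $s$, write $A_s=\{z_1<\dots<z_m\}$. Summation by parts and
Lemma~\ref{lem:mono} give
\begin{equation}\label{eq:abel}
Y_s=\sum_{i=1}^{m-1}\bigl(\phi(z_{i+1})-\phi(z_i)\bigr)\sum_{j>i}f_s(z_j)
\ge\frac{\|f_s\|_1}{2m^2}\sum_{i<j}\bigl(\phi(z_j)-\phi(z_i)\bigr)\ge0.
\end{equation}
We used the fact that the gap between $z_i$ and $z_{i+1}$ separates exactly
$i(m-i)$ pairs.

Let $\delta:=e^{-2\pi^2}/64$. Call $A_{t+T}$ \emph{spread} if at least half of its
$\binom m2$ pairs are more than $\delta N$ apart. In that case, \eqref{eq:phi} shows
that the last sum in \eqref{eq:abel} is at least
$\binom m2\delta^2\ge m^2\delta^2/4$, so $\|f_{t+T}\|_1\le8\delta^{-2}Y_{t+T}$.

By \eqref{eq:close} and Markov's inequality, given $\cF_t$, the set $A_{t+T}$ fails
to be spread with probability at most $32\delta=\frac12e^{-2\pi^2}$. On that event
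we use $\|f_{t+T}\|_1\le\|f_t\|_1$.\qed

\subsection{Proof of Proposition \ref{prop:L2}}

Since $f_{t+T}$ is monotone on $A_{t+T}$, its largest absolute value is attained at
an end of this set. By \eqref{eq:Q},
\[
\|f_{t+T}\|_\infty\le\sum_{x\in A_t}|f_t(x)|\,\bigl(Q(x,\min A_{t+T})+Q(x,\max A_{t+T})\bigr).
\]
Now $\E[Q(x,\max A_{t+T})\mid\cF_t]$ is the probability, given $\cF_t$, that the card
at $x$ is the rightmost hidden card a time $T$ later. By \eqref{eq:last} it is at
most $26/m$, and likewise for the minimum. Hence
\[
\E\bigl[\|f_{t+T}\|_\infty\bigm|\cF_t\bigr]\le\frac{52}m\|f_t\|_1.
\]
Since $\|f_{t+T}\|_2^2\le\|f_t\|_1\|f_{t+T}\|_\infty$, the result follows.\qed

\section{Lower bounds for the mixing times}

Fix $k\le N/2$ and $t\ge0$, and set $\eta:=225e^{2\lambda t}/k$. We prove that
\begin{equation}\label{eq:lower}
d^{N,k}(t)\ge1-2\eta,\qquad d^{N,k}_S(2t)\ge1-4\eta.
\end{equation}
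Taking $t=(\frac12\log k-s)/\lambda$ with $s=s(\eps)$ large gives the lower bounds
in Theorem~\ref{thm:ex}; if this time is negative there is nothing to prove. By
Section~\ref{sec:links}, the lower bounds in Theorems~\ref{thm:main} and
\ref{thm:sep} follow.

\subsection{Total variation}\label{sec:lowTV}

Let $n:=\lfloor N/2\rfloor$. Let $Z(B)$ be the number of points of $B$ to the right
of $n$, and let $\bar Z:=\mu_k(Z)$. By Lemma~\ref{lem:corr} with $w\equiv1$, the
events $\{\sigma_t(a)>n\}$ are pairwise negatively correlated. So $Z$ has variance
at most $k/4$ under every $P_t^B$, and in the limit also under $\mu_k$.

Let $B^-$ and $B^+$ be the sets of the $k$ leftmost and the $k$ rightmost sites, and
write $P_t^\pm:=P_t^{B^\pm}$. For either sign, $h:=\pm(q_t\one_{B^\pm}-k/N)$ is
increasing and has sum zero. Since $n(N-n)\ge2N^2/9$, Lemma~\ref{lem:mono} gives
\[
\pm\bigl(P_t^\pm(Z)-\bar Z\bigr)=\sum_{x>n}h(x)\ge\frac{\|h\|_1}9
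\ge\frac19\sum_xh(x)\phi(x)=\frac{e^{-\lambda t}}9\,\frac{\sin(\pi k/N)}{2\sin(\pi/2N)}
\ge\frac{ke^{-\lambda t}}{15}.
\]
With $D:=ke^{-\lambda t}/30$, Chebyshev's inequality yields
\begin{equation}\label{eq:cheb}
P_t^+(Z\le\bar Z+D)\le\eta,\qquad P_t^-(Z\ge\bar Z-D)\le\eta,\qquad
\mu_k(|Z-\bar Z|\ge D)\le\eta.
\end{equation}
Hence $\|P_t^+-\mu_k\|_{\TV}\ge1-2\eta$. This completes the proof of
Theorem~\ref{thm:main}.\qed

\subsection{Separation}

We combine \eqref{eq:cheb} with the argument of \cite[Section 7.1]{Lac}. It uses
the classical FKG inequality \cite{FKG}: under the uniform law on a finite
distributive lattice, an increasing function and a decreasing function have
nonpositive covariance.

Order the sets $\{z_1<\dots<z_k\}$ coordinatewise. They form a distributive lattice
with extreme elements $B^\pm$. The dynamics preserves this order if the $i$th
particles of two copies attempt the same jumps. By symmetry of the kernel, the
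densities $u^\pm:=P_t^\pm/\mu_k$ satisfy $u^\pm(B)=P_t^B(B^\pm)/\mu_k(B^\pm)$. So
$u^+$ is increasing and $u^-$ is decreasing.

We may assume $\eta<1/2$. Then a median $r$ of $Z$ under $\mu_k$ satisfies
$|r-\bar Z|<D$. The sets $\{Z\le r\}$ and $\{Z\ge r\}$ cover the state space, and
each has measure at least $1/2$. Both are sublattices, because $Z$ sends joins to
maxima and meets to minima. Applying \eqref{eq:half}, the FKG inequality on each of
these two sets $U$, and then \eqref{eq:cheb}, we obtain
\[
\frac{P_{2t}^+(B^-)}{\mu_k(B^-)}=\mu_k(u^+u^-)
\le\sum_U\frac{P_t^+(U)P_t^-(U)}{\mu_k(U)}
\le2P_t^+(Z\le r)+2P_t^-(Z\ge r)\le4\eta.
\]
This proves the second half of \eqref{eq:lower}, and completes the proof of
Theorem~\ref{thm:sep}.\qed

\section{The upper bound for the exclusion process}\label{sec:ex}

\begin{proposition}\label{prop:ex}
For every $k$-subset $B$ and every $t\ge0$, we have
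$H(P^B_{t+T}\mid\mu_k)\le(8k/N)\,\Xi(t)$.
\end{proposition}

Take $t=(\frac12\log k+s)/\lambda$ with $s\ge\pi^2$. Since $\sqrt k\log N\le N$, the
proposition and \eqref{eq:Xi} give $d^{N,k}(t+T)^2\le Ce^{-s}$. In view of
Section~\ref{sec:links}, this completes the proof of Theorem~\ref{thm:ex}.

\begin{proof}[Proof of Proposition \ref{prop:ex}]
A product of i.i.d.\ transpositions has the same law as its inverse. So $P^B_{t+T}$
is the law of $\sigma_{t+T}^{-1}(B)$, whose indicator function is
$\xi_m:=\one\{\sigma_{t+T}(m)\in B\}$, $m\in[N]$. We apply the chain rule to
$\xi_N,\dots,\xi_1$. The last term is zero.

Fix $m\ge2$, and write $f:=f^{(m)}_{t+T}$ and $f(B):=\sum_{y\in B}f(y)$. Under
$\mu_k$, the $m$th coordinate given the higher ones is Bernoulli with parameter
\[
\rho:=(k-\xi_{m+1}-\dots-\xi_N)/m=|A_{t+T}\cap B|/m.
\]
For the shuffle, $\xi_m$ given $\cF_{t+T}$ is Bernoulli with parameter $\rho+f(B)$.
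By \eqref{eq:pinsker} and Jensen's inequality, the $m$th term of the chain rule is
at most the expectation of $f(B)^2/(\rho(1-\rho))$. This ratio is read as zero when
$\rho\in\{0,1\}$, in which case $f(B)=0$. Since $f(B)=-f([N]\setminus B)$, the
Cauchy--Schwarz inequality gives
\[
\frac{f(B)^2}{\rho(1-\rho)}\le\frac{2f(B)^2}{\rho}+\frac{2\rho f(B)^2}{1-\rho}
\le2m\sum_{y\in B}f(y)^2+2m\rho\|f\|_2^2.
\]
As $Q$ is doubly stochastic, \eqref{eq:Q} implies
$f(y)^2\le\sum_xf_t(x)^2Q(x,y)$ and $\|f\|_2\le\|f_t\|_2$. Finally, \eqref{eq:q}
gives
\[
\E[Q(x,y)\mid\cF_t]=q_T(x,y)\le2/N,\qquad \E[\rho\mid\cF_t]\le2k/N.
\]
The $m$th term is thus at most $(8k/N)\,m\E\|f_t^{(m)}\|_2^2$. Sum over $m$.
\end{proof}

\appendix
\section{Returning to discrete time}

The shuffle of the introduction is the chain of Section~\ref{sec:hide}, indexed by
the number $n$ of rings. Let $\widehat d(n)$ and $\widehat\Xi(n)$ be the analogues
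of $d^N$ and $\Xi$ after $n$ rings. The proof of Lemma~\ref{lem:basic} shows that
$\widehat\Xi$ is decreasing and that $2\widehat d(n)^2\le\widehat\Xi(n)$. The
function $\widehat d$ is decreasing as well.

The number $K$ of rings before time $t$ is Poisson with mean $2(N-1)t$, and is
independent of the sequence of edges and coins. Therefore
\[
\Xi(t)=\E\,\widehat\Xi(K)\ge2\widehat d(n)^2\,\PP(K\le n),\qquad
d^N(t)\le\E\,\widehat d(K)\le\widehat d(n)+\PP(K<n).
\]
For $t=O(N^2\log N)$, we have $|K-2(N-1)t|<N^3$ with probability tending to one.
By \eqref{eq:Xi} and \eqref{eq:lower}, the discrete shuffle thus has $\eps$-mixing
time $\pi^{-2}N^3\log N+O_\eps(N^3)$.

\begin{thebibliography}{99}

\bibitem{Ald} D. Aldous, Random walks on finite groups and rapidly mixing Markov
chains, in \emph{S\'eminaire de Probabilit\'es XVII}, Lecture Notes in Math. 986,
Springer, 1983, 243--297.

\bibitem{Def} C. Defant, Cutoff for the adjacent transposition shuffle on a cycle,
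arXiv:2609.40076 (2026).

\bibitem{FKG} C. M. Fortuin, P. W. Kasteleyn and J. Ginibre, Correlation
inequalities on some partially ordered sets, \emph{Comm. Math. Phys.} 22 (1971),
89--103.

\bibitem{HKS} J. Hermon, G. Kozma and J. Salez, Universality of cutoff for the
exclusion process, arXiv:2609.31187 (2026).

\bibitem{J1} Y. Jiang, Cutoff for the overhand shuffle, arXiv:2610.00137 (2026).

\bibitem{J2} Y. Jiang, Cutoff and a Gaussian-shift profile for the Rudvalis
shuffle, arXiv:2611.01597 (2026).

\bibitem{Lac} H. Lacoin, Mixing time and cutoff for the adjacent transposition
shuffle and the simple exclusion, \emph{Ann. Probab.} 44 (2016), 1426--1487.

\bibitem{Lac2} H. Lacoin, The simple exclusion process on the circle has a
diffusive cutoff window, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 53
(2017), 1402--1437.

\bibitem{LPW} D. A. Levin, Y. Peres and E. L. Wilmer, \emph{Markov Chains and
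Mixing Times}, Amer. Math. Soc., 2009.

\bibitem{Lig} T. M. Liggett, \emph{Interacting Particle Systems}, Springer, 1985.

\bibitem{Mor1} B. Morris, The mixing time for simple exclusion, \emph{Ann. Appl.
Probab.} 16 (2006), 615--635.

\bibitem{Mor2} B. Morris, Improved mixing time bounds for the Thorp shuffle and
$L$-reversal chain, \emph{Ann. Probab.} 37 (2009), 453--477.

\bibitem{NN} D. Nam and E. Nestoridi, Cutoff for the cyclic adjacent transposition
shuffle, \emph{Ann. Appl. Probab.} 29 (2019), 3861--3892.

\bibitem{PW} Y. Peres and P. Winkler, Can extra updates delay mixing?,
\emph{Comm. Math. Phys.} 323 (2013), 1007--1016.

\bibitem{TY} P. Tang and S. Yang, Cutoff of the interchange process with
inhomogeneous conductances, arXiv:2611.36779 (2026).

\bibitem{Wil} D. B. Wilson, Mixing times of lozenge tiling and card shuffling
Markov chains, \emph{Ann. Appl. Probab.} 14 (2004), 274--325.

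\end{thebibliography}

\end{document}
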